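# Large-degree asymptotics of the Gromov–Witten invariants of the quintic, and the radius of convergence of mirror maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove, in every genus, the large-degree asymptotic formula for the Gromov–Witten invariants of the quintic threefold predicted by Candelas–de la Ossa–Green–Parkes and Bershadsky–Cecotti–Ooguri–Vafa. The main step is a proof of the Krattenthaler–Rivoal conjecture that the conifold point is the unique dominant singularity of a hypergeometric mirror map of order at least four.

## 1. Introduction

Fix integers $M_1,\dots,M_l\ge2$ and put $M=\max M_i$. Let $\alpha_1\le\dots\le\alpha_n$ list, with multiplicity, the fractions $r/M_i\in(0,1)$ with $\gcd(r,M_i)=1$. Thus $\alpha_1=1/M$. Define
$$
a(s)=\prod_{j=1}^n\frac{\Gamma(\alpha_j+s)}{\Gamma(\alpha_j)\Gamma(1+s)},\qquad
\varpi(x)=\sum_{m\ge0}a(m)x^m,\qquad
q(x)=x\exp\frac{\sum_{m\ge0} a'(m)x^m}{\varpi(x)}.
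$$
The inverse series $x(q)$ is the *mirror map*. The customary variable is $z=x/C$, where $\log C=-a'(0)$. For $n\ge4$ the series converge at the conifold point $x=1$, and we write
$$q_c=q(1)=e^{-\tau}.$$

The quintic corresponds to $\alpha=(\frac15,\frac25,\frac35,\frac45)$, for which $\tau\approx7.59$. Let $N_{g,d}$ be its Gromov–Witten invariants and $\mathrm{GV}_{g,d}$ its Gopakumar–Vafa invariants.

### Previous work

Candelas, de la Ossa, Green and Parkes [CdGP, (5.17)] for $g=0$, and Bershadsky, Cecotti, Ooguri and Vafa [BCOV, (7.8)] for all $g$, predicted that
$$N_{g,d}\sim \mathrm{const}\cdot d^{2g-3}(\log d)^{2g-2}e^{\tau d}.$$
Alexandrov, Klemm and Pioline [AKP] recently derived the constants from the behaviour at the conifold, correcting the one in [CdGP], and tested them numerically. To turn such a local computation into a proof, one must exclude all other singularities in $|q|\le q_c$.

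To my knowledge, the best rigorous results were the following.

* The potentials $F_g=\sum_d N_{g,d}q^d$ converge near $0$, so $N_{g,d}$ grows at most exponentially ([G, LLY] for $g=0$, [Z] for $g=1$, [CGL1] for $g\ge2$).
* Chang, Guo, You and Zhang [CGYZ] proved the conifold gap. This is a local statement at $x=1$, in a different frame.
* Krattenthaler and Rivoal [KR, Theorem 1.4] proved that for $n\ge4$ the radius of convergence of $x(q)$ is at most $q_c$. They conjectured equality, with $q_c$ the only singularity on the circle [KR, Conjecture 1.7]. They also settled the classical cases $n\le3$.

### New results

Define $c_g>0$ by $\sum_{g\ge0} c_g\xi^{2g-2}=(2\sin\frac\xi2)^{-2}$. Thus $c_0=1$ and $c_g=|\mathsf B_{2g}|/(2g\,(2g-2)!)$ for $g\ge1$, where $\mathsf B_{2g}$ is the Bernoulli number.

**Theorem A.** *For the quintic threefold and each fixed $g\ge0$, as $d\to\infty$,*
$$
N_{g,d}=\frac{c_g}{d}\left(\frac{\tau\, d\log d}{4\pi^2}\right)^{2g-2}e^{\tau d}\left(1+O\!\left(\frac{\log\log d}{\log d}\right)\right).
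$$
*The same formula holds for $\mathrm{GV}_{g,d}$. In particular, both are positive for all large $d$, and every $F_g$ has radius of convergence exactly $q_c$.*

**Theorem B.** *Let $M_1,\dots,M_l$ be arbitrary, with $n\ge4$.*

1. *The mirror map has radius of convergence $q_c$, and $q_c$ is its only singularity on $|q|=q_c$.*
2. *For $k\ge0$ and $m\ge k+1$, the coefficient of $x^m$ in $(x-1)^kq(x)$ is positive.*

Part 1 is Conjecture 1.7 of [KR]. Part 2 is their Conjecture 1.9 for $n\ge4$.

The results from Gromov–Witten theory that we use are stated in §5. The recent preprint [CGYZ] is needed only to identify the leading constant when $g\ge3$.

### Method

We use the idea of Alim, Movasati, Scheidegger and Yau [AMSY]. They regard $F_g$ as a single algebraic function on a space of frames of de Rham cohomology. Its $q$-expansion is its restriction to one leaf of an algebraic vector field. Along a leaf the Gauss–Manin matrix has only superdiagonal entries, so the periods are iterated integrals. They remark that the global behaviour of the leaf is not understood.

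Frames of this kind can be attached to any flag of solutions, wherever the Wronskians of the flag do not vanish. In §3 we use the iterated integrals to show that, for a real flag beginning with the vanishing period, the frame exists along the whole cut $(1,\infty)$. It follows that a certain period curve is convex, which gives Theorem B (§4). In §5 we restrict the same algebraic function $F_g$ to two leaves and compare them to obtain Theorem A.

## 2. Periods

In §§2–3, let $n\ge2$ and let $0<\alpha_1\le\dots\le\alpha_n<1$ be arbitrary real numbers. Put $x=e^u$, $D=x\,d/dx=d/du$, and $\gamma=n-1-\sum\alpha_j>-1$. The hypergeometric equation
$$D^ny=x\prod_j(D+\alpha_j)\,y\tag{1}$$
has exponents $0,1,\dots,n-2,\gamma$ at $x=1$, and exponents $\alpha_j$ at $\infty$.

Let $Y=\sum Y_j$, where the $Y_j>0$ are independent random variables with densities $\pi^{-1}\sin(\pi\alpha_j)(e^y-1)^{-\alpha_j}$. The beta integral gives $a(s)=\mathbb E\,e^{-sY}$. Hence
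$$\varpi(x)=\mathbb E\,\frac1{1-xe^{-Y}}\qquad\text{on }\Omega=\mathbb C\setminus[1,\infty).$$
This function has no zeros in $\Omega$, since $\operatorname{Im}\varpi$ has the sign of $\operatorname{Im}x$ and $\varpi>0$ on $(-\infty,1)$.

**The vanishing period.** Put $\psi(t)=t/(e^t-1)$. On $\mathbb R$ it is positive and decreasing, with $\psi(t)\ge-t$ and $|\psi'/\psi|\le1$. Writing the convolution as an integral over a simplex, we find that $Y$ has density $u^\gamma R(u)$ on $u>0$, where
$$
R(u)=\frac{1}{\Gamma(\gamma+1)\prod\Gamma(\alpha_j)}\;\mathbb E\prod_j\psi(uT_j)^{\alpha_j}\tag{2}
$$
and $(T_j)$ has the Dirichlet distribution with parameters $1-\alpha_j$. The function $R$ is positive and analytic on all of $\mathbb R$.

Set $\rho(u)=|u|^\gamma R(u)$ for $u\ne0$. For $u>0$, the Plemelj formula gives $\operatorname{Im}\varpi(e^u+i0)=\pi\rho(u)$. So $\rho$ solves (1) for $u>0$, and by analytic continuation also for $u<0$. Since $\psi(t)\ge-t$, there is $c>0$ with
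$$\rho(u)\ge c|u|^{n-1}\qquad(u<0).\tag{3}$$

**The Frobenius basis.** For $u<0$ and $0\le k\le n-1$, put
$$
y_k(u)=\partial_s^k\big|_{s=0}\sum_{m\ge0}a(m+s)e^{(m+s)u}=\mathbb E\,\frac{(u-Y)^k}{1-e^{u-Y}}.
$$
These form a basis of solutions of (1). For $k\ge1$ the last expression is holomorphic in $|\operatorname{Im}u|<2\pi$, and it defines $y_k$ on all of $\mathbb R$. For $u>0$ put $y_0=\operatorname{Re}\varpi(e^u+i0)$. The function
$$V(u)=-y_1(u)=\mathbb E\,\psi(u-Y)$$
is positive and decreasing on $\mathbb R$, and $\log q=-V/\varpi$.

**Mellin transforms.** Let $\chi(\beta)=\pi\cot\pi\beta$. For $0<\beta<\alpha_1$,
$$
\int_{\mathbb R}y_k\,e^{\beta u}du=a(-\beta)\chi^{(k)}(\beta),\qquad \int_0^\infty\rho\, e^{\beta u}du=a(-\beta).\tag{4}
$$
For $k\ge1$ this follows from Fubini's theorem and $\int_{\mathbb R}\psi(t)e^{\beta t}dt=\pi^2/\sin^2\pi\beta$. For $k=0$, start from
$$\int_0^\infty\varpi(-x)x^{\beta-1}dx=a(-\beta)\,\pi/\sin\pi\beta$$
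and rotate the ray of integration through the upper half-plane. The local exponents of (1) justify the rotation.

## 3. The frame exists along the whole cut

Write $W(\cdots)$ for the Wronskian with respect to $u$.

**Theorem C.** *For $u>0$ and $1\le k\le n-1$, we have $W(y_0,\dots,y_{k-1},\rho)>0$.*

We prove this by deforming $\alpha$. The next lemma prevents zeros from appearing at finite $u$. It is a variant of classical facts about disconjugacy and the Frobenius–Pólya factorization [P, C].

**Lemma 1.** *Let $v_0,\dots,v_{N-1}$ be real analytic on $\mathbb R$, and put $W_k=W(v_0,\dots,v_{k-1})$. Suppose that real smooth functions $v_j^{[m]}$ converge to $v_j$ locally uniformly with all derivatives, and that their Wronskians $W_1^{[m]},\dots,W_N^{[m]}$ have no zeros. If $W_N$ has no zeros, then no $W_k$ has a zero.*

*Proof.* The $v_j$ are analytic and independent, so no $W_k$ vanishes identically. Suppose $v_0(u_0)=0$. Choose $b<u_0<b'$ with all $W_k(b)\neq0$ and $v_0(b')\ne0$.

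Make a unipotent triangular change of basis so that $v_j^{[m]}$ vanishes to order $j$ at $b$. These changes converge as $m\to\infty$ and preserve the Wronskians. Omitting the superscript $[m]$, and putting $W_0=1$, we then have
$$
\frac{v_j}{v_0}(u)=\int_b^uI_1(u_1)\int_b^{u_1}I_2(u_2)\cdots\int_b^{u_{j-1}}I_j(u_j)\,du_j\cdots du_1,\qquad I_i=\frac{W_{i+1}W_{i-1}}{W_i^2}.
$$
Each $I_i$ has constant sign, so the absolute value of this ratio increases on $[b,b']$. Therefore
$$|v_j^{[m]}(u_0)|\le|v_0^{[m]}(u_0)|\cdot\big|v_j^{[m]}(b')/v_0^{[m]}(b')\big|\longrightarrow0.$$
All the $v_j$ thus vanish at $u_0$, contradicting $W_N(u_0)\ne0$.

So $v_0$ has no zeros. Now apply induction on $N$ to the functions $(v_j/v_0)'$, $j\ge1$, whose Wronskians are $W_{k+1}/v_0^{k+1}$. ∎

*Proof of Theorem C.*

**Step 1: removing the singularity at $u=0$.** Put
$$r(u)=u\rho'/\rho=\gamma+uR'/R,\qquad v_j=ry_j-uy_j'\quad(0\le j\le n-2).$$
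Then $r$ is analytic on $\mathbb R$, and $r(u)=O(1+|u|)$ by (2). The $v_j$ with $j\ge1$ are analytic on $\mathbb R$.

So is $v_0$. To see this, take $u<0$, write $u=(u-Y)+Y$ inside the expectation for $uy_0'$, and integrate the second term by parts, using $(y\rho)'=(1+r)\rho$. The result is
$$
v_0(u)=\mathbb E\left[\psi'(u-Y)-\psi(u-Y)\,\frac{r(u)-r(Y)}{u-Y}\right].\tag{5}
$$
The right side is analytic on $\mathbb R$. Continuing through the upper half-plane shows that it also equals $v_0$ for $u>0$, because $r\rho-u\rho'=0$.

Since $v_j=-u\rho\,(y_j/\rho)'$, we have
$$
W_k:=W(v_0,\dots,v_{k-1})=u^k\,W(y_0,\dots,y_{k-1},\rho)/\rho.\tag{6}
$$
We shall prove that $W_k>0$ on all of $\mathbb R$.

For $n\ge3$ we also allow $\alpha_n=1$, with $Y_n=T_n=0$. In that case $\rho$ and $W_1,\dots,W_{n-2}$ are those of the shorter list $(\alpha_1,\dots,\alpha_{n-1})$.

The laws of $Y$ and $T$ depend continuously on $\alpha$, and $Y$ has a locally uniformly bounded exponential moment. So, by (2), (5) and the formula for $y_j$, the $v_j$ and all their derivatives are continuous in $(u,\alpha)$, including at $\alpha_n=1$.

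**Step 2: the end $u\to-\infty$.** Up to exponentially small errors, $y_j$ is a monic polynomial of degree $j$. Hence, up to such errors, $\rho$ is a polynomial $P(u)=\sum_{j<n} b_j(-u)^j$ with coefficients continuous in $\alpha$. Therefore
$$W(y_0,\dots,y_{k-1},\rho)=\Big(\prod_{j<k}j!\Big)P^{(k)}(u)+O(e^{u/2}),$$
locally uniformly in $\alpha$.

If $\alpha_n<1$, then $b_{n-1}>0$ by (3). So, by (6), each $W_k$ has a positive limit at $-\infty$.

If $\alpha_n=1$, then $b_{n-1}=0$ and $b_{n-2}>0$. Near such a parameter, $b_{n-1}\ge0$ and $b_{n-2}$ is bounded below by a positive constant.

In both cases, $W_1,\dots,W_{n-2}$ have no zeros on a half-line $u\le-u_0$, where $u_0$ can be chosen locally uniformly in $\alpha$.

**Step 3: the top Wronskian.** Let $\alpha_n<1$. By Abel's formula, the Wronskian of $n$ solutions of (1) on $u<0$ is a multiple of $(1-e^u)^{-\sum\alpha_j}$. So (6) gives
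$$W_{n-1}=c\,\psi^{\sum\alpha_j}/R$$
on $u<0$, and hence on $\mathbb R$. Step 2 shows that $c>0$. Thus $W_{n-1}>0$, which settles the case $n=2$.

**Step 4: the end $u\to+\infty$.** Let $n\ge3$, and let $\alpha$ lie in
$$\mathcal A=\{0<\alpha_1<\dots<\alpha_n\le1\}.$$
Equation (1) has a basis $f_i=e^{-\alpha_iu}(1+O(e^{-u}))$ on $u>0$, continuous in $\alpha$. The coordinates of $\rho$ and $y_k$ in this basis are therefore continuous as well.

Continue (4) meromorphically in $\beta$ and compare the poles at $\beta=\alpha_i$, for $i<n$. The coefficient of $f_i$ in $\rho$ is
$$e_i=\frac{\prod_{j\ne i}\Gamma(\alpha_j-\alpha_i)}{\Gamma(1-\alpha_i)^n\prod_j\Gamma(\alpha_j)}\ne0,$$
and its coefficient in $y_k$ is $e_i\chi^{(k)}(\alpha_i)$.

For $k\le n-2$, the Cauchy–Binet formula now gives
$$W(y_0,\dots,y_{k-1},\rho)=e^{-(\alpha_1+\dots+\alpha_{k+1})u}\,(C_k+o(1)),$$
locally uniformly on $\mathcal A$, where
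$$
C_k=\pm\prod_{i\le k+1}e_i\prod_{i<j\le k+1}(\alpha_j-\alpha_i)\cdot\det\big(1,\chi(\alpha_i),\dots,\chi^{(k-1)}(\alpha_i)\big)_{i\le k+1}.
$$
The derivative $\chi^{(j)}$ is a polynomial of degree exactly $j+1$ in $\chi$, and $\chi$ is injective on $(0,1)$. So the last determinant is a nonzero multiple of a nonzero Vandermonde determinant, and $C_k\ne0$.

**Step 5: deformation.** We use induction on $n$. Let $\mathcal G\subset\mathcal A$ be the set of parameters for which $W_1,\dots,W_{n-2}$ have no real zeros. It is open by Steps 1, 2 and 4. By the induction hypothesis it contains the face $\alpha_n=1$. Hence it meets the connected set $\mathcal A^\circ=\mathcal A\cap\{\alpha_n<1\}$.

By Lemma 1 and Step 3, $\mathcal G\cap\mathcal A^\circ$ is closed in $\mathcal A^\circ$. So $\mathcal A^\circ\subset\mathcal G$. A second application of Lemma 1 covers lists with repeated entries. Finally, Step 2 shows that the signs are positive. ∎

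## 4. Proof of Theorem B

Return to the parameters of §1, with $n\ge4$. They are symmetric under $\alpha\mapsto1-\alpha$, so $\gamma=n/2-1\ge1$. The density of $Y$, extended by zero, is then locally Lipschitz. Hence $\varpi$ is continuous up to both banks of the cut, including at $x=1$.

Define
$$h(u)=\frac{\varpi(e^u+i0)}{V(u)},\qquad h_c=h(0)=\frac1\tau,\qquad \eta(\beta)=\frac{\sin\pi\beta}{\pi}e^{i\pi\beta}.$$
Thus $q(e^u+i0)=e^{-1/h(u)}$. For $u<0$ we have $0<h(u)<h_c$, since $\varpi$ increases and $V$ decreases.

By [KR, Theorem 1.3 and §3], $\log q\to-\pi\cot(\pi/M)+i\pi$ as $x\to\infty$ in the upper half-plane. Hence $h(\infty)=\eta(1/M)$.

**Lemma 2.** *As $u$ runs over $[0,\infty]$, $\arg h(u)$ increases strictly from $0$ to $\pi/M$. The set*
$$K=\{t\,h(u):0\le t\le1,\ 0\le u\le\infty\}$$
*is convex, and it contains $\eta(\beta)$ for $0<\beta\le1/M$.*

*Proof.* Put $\phi=\arg h$, which lies in $(0,\pi)$ for $u>0$. By Theorem C, $\phi'=\pi W(y_0,\rho)/|\varpi|^2>0$.

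Write $1/|h|=S(\phi)$, so that $(y_0,\pi\rho,V)=|\varpi|(\cos\phi,\sin\phi,S)$. Then
$$|\varpi|^3(\phi')^3\,(S''+S)=W(y_0,\pi\rho,V)=\pi W(y_0,y_1,\rho)>0.$$
Thus $w\mapsto|w|S(\arg w)$ is convex on the sector $0\le\arg w\le\pi/M$. The set $K$ is where this function is at most $1$, so $K$ is convex.

By (4), for $\beta<1/M$ the point $\eta(\beta)$ is the mean of $h$ over $\mathbb R$ with respect to the positive weight $Ve^{\beta u}$. So it lies in $K$. ∎

**Proposition 3.** *We have $|q(x\pm i0)|>q_c$ for $1<x\le\infty$.*

*Proof.* The inequality says that $h(u)$ lies outside the closed disc with diameter $[0,h_c]$. It suffices to show that $h(u)$ lies outside the rectangle $[0,h_c]\times[0,h_c/2]$. For this it is enough to find, on each ray $0<\arg w\le\pi/M$, a point of $K$ outside the rectangle.

By convexity, either of the following conditions suffices.

* **(a)** $\operatorname{Re}h(\infty)>h_c$. In this case use the segment from $h_c$ to $h(\infty)$.
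* **(b)** $\operatorname{Im}h(\infty)>h_c/2$, and some $p\in K$ has $\operatorname{Re}p>h_c$ and $\operatorname{Im}p>h_c/2$. In this case use the broken line through $h_c$, $p$ and $h(\infty)$.

We first record some bounds. Let $\Psi=\Gamma'/\Gamma$ and $\ell=\mathbb EY=\sum_j(\Psi(1)-\Psi(\alpha_j))$. Then $V(u)\ge\ell-u$, so $h_c\le\varpi(1)/\ell$.

The list $\alpha$ contains two disjoint pairs $\{\beta,1-\beta\}$, one of them with $\beta=1/M$. The sequence $m(\beta)_m(1-\beta)_m/m!^2$ increases to $\sin(\pi\beta)/\pi$. Hence
$$a(m)\le\frac{\sin(\pi/M)}{\pi^2m^2}\quad(m\ge1),\qquad \varpi(1)\le1+\frac{\sin(\pi/M)}6.\tag{7}$$
By concavity of $\Psi$, a pair contributes at least $\max(1/\beta,\log16)$ to $\ell$. For $\beta=\frac12,\frac13,\frac14$ it contributes exactly $\log16$, $\log27$, $\log64$.

*Case $M\ge5$.* With $w=1/M\le\frac15$,
$$h_c\le w\,\frac{1+0.524w}{1+2.77w}<w(1-6.58w^2)\le\frac{\sin2\pi w}{2\pi}=\operatorname{Re}h(\infty).$$
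The middle inequality holds because $2.77-6.58w-18.23w^2>0.72$. So (a) holds.

*Case $M=4$.* Here $a(1)\le3/64$. Using (7) for $m\ge2$ gives $\varpi(1)<1.1$. Also $\ell\ge\log1024>6.93$. Thus $h_c<1/(2\pi)=\operatorname{Re}h(\infty)$, and (a) holds.

In the remaining cases $M\le3$. Then $\operatorname{Im}h(\infty)\ge3/(4\pi)>7/(6\log256)\ge h_c$, so we only need to find the point $p$.

*Case $M\le3$, $n\ge5$.* Besides the two pairs there is another $\alpha_j\le\frac12$. This halves the bound on $a(m)$, so $\varpi(1)\le13/12$. Again $\ell\ge\log1024$, and so $h_c<1/(2\pi)$. Take $p=\eta(\frac14)=(1+i)/(2\pi)$.

*Case $M\le3$, $n=4$.* Let $p\in K$ be the mean of $h$ over $u>0$ with weight $V$. Subtract the integrals over $u<0$ from (4) and let $\beta\to0$. This gives
$$
\int_0^\infty hV\,du=\ell-\sum_{m\ge1}\frac{a(m)}m+i\pi
$$
and, using $V\ge\ell-u$,
$$
\int_0^\infty V\,du\le\frac{\mathbb EY^2}2+\frac{\pi^2}3=\frac{\ell^2}2+\frac{\pi^2}2\big(\csc^2\pi\alpha_1+\csc^2\pi\alpha_2\big)=:\sigma.
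$$
By (7), $\sum_{m\ge1} a(m)/m\le\zeta(3)/\pi^2<0.122$ and $h_c\le7/(6\ell)$. The three possible lists give the following bounds.

| $(\alpha_1,\alpha_2)$ | $\ell$ | $\sigma<$ | $\operatorname{Re}p>$ | $\operatorname{Im}p>$ | $h_c<$ |
|---|---|---|---|---|---|
| $(\frac12,\frac12)$ | $\log256$ | 25.25 | 0.214 | 0.124 | 0.211 |
| $(\frac13,\frac12)$ | $\log432$ | 29.93 | 0.198 | 0.104 | 0.193 |
| $(\frac13,\frac13)$ | $\log729$ | 34.89 | 0.185 | 0.090 | 0.178 |

Condition (b) holds in each row. ∎

*Proof of Theorem B.* The function
$$q(x)=x\exp\left(-\frac1{\varpi(x)}\,\mathbb E\,\frac{Y}{1-xe^{-Y}}\right)$$
is holomorphic on $\Omega$. Its only zero is a simple zero at $0$. It extends continuously to the compactification of $\Omega$ obtained by adding the two banks of the cut and $\infty$. Let $\Sigma$ be the compact set of its boundary values. By Proposition 3, $\Sigma$ meets the disc $|q|\le q_c$ only at $q_c$.

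Let $U\ni0$ be a connected open set disjoint from $\Sigma$. The map $q:q^{-1}(U)\to U$ is proper. Counting the preimages of $0$ shows that it has degree one. Thus
$$q:q^{-1}(U)\to U\ \text{ is biholomorphic.}\tag{8}$$

Take for $U$ the component of $\mathbb C\setminus\Sigma$ containing $0$. Then $x(q)$ is holomorphic near every point of $\{|q|\le q_c\}\setminus\{q_c\}$. Its radius of convergence is at most $q_c$ by [KR, Theorem 1.4]. This proves part 1.

Since $K$ contains every $\eta(\beta)$ with $0<\beta\le1/M$, we have $S(\phi)\le\pi/\sin\phi$. Hence $\operatorname{Im}(-1/h)=S\sin\phi$ lies in $[0,\pi]$. So $\operatorname{Im}q(x+i0)\ge0$ on the cut, with strict inequality for $x>1$ close to $1$. As $q$ is bounded, Cauchy's formula gives, for $m\ge k+1$,
$$[x^m]\,(x-1)^kq(x)=\frac1\pi\int_1^\infty(x-1)^k\operatorname{Im}q(x+i0)\,\frac{dx}{x^{m+1}}>0.$$
This proves part 2. ∎

## 5. Proof of Theorem A

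Now let $\alpha=(\frac15,\frac25,\frac35,\frac45)$. Put
$$\delta=1-x,\quad J=D\log q,\quad A=\frac{DJ}J,\quad B_k=\frac{D^k\varpi}\varpi,\quad X=-\frac x\delta.$$
Give the Yamaguchi–Yau generators $A,B_1,B_2,B_3,X$ the weights $1,1,2,3,1$. In these coordinates the vector field of [AMSY] becomes, after rescaling, the following system [YY; CGL2, §1]:
$$
\begin{aligned}
&DX=X-X^2,\qquad DB_1=B_2-B_1^2,\qquad DB_2=B_3-B_1B_2,\\
&DB_3=-B_1B_3-X\big(2B_3+\tfrac75B_2+\tfrac25B_1+\tfrac{24}{625}\big),\\
&DA=-A^2+2B_1^2-2AB_1-4B_2-X\big(A+2B_1+\tfrac25\big).
\end{aligned}
$$
Thus $D$ raises weight by at most one.

### 5.1 Results used

Include the classical terms $\frac56\log^3q$ in $F_0$ and $-\frac{25}{12}\log q$ in $F_1$. For $2g-2+m>0$, put
$$P_{g,m}=\Big(\frac5{\delta\varpi^2}\Big)^{g-1}J^m\Big(q\frac d{dq}\Big)^mF_g.$$

**(I) Genus zero and one** [G, LLY, Z]. We have
$$P_{0,3}=1,\qquad P_{1,1}=-\tfrac1{12}X-\tfrac12A-\tfrac{31}3B_1-\tfrac{25}{12}.$$

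**(II) The Feynman rule** [CGL2, Main Theorem]. For $g\ge2$, a sum over stable graphs of genus $g$, with constant symmetry factors, equals a polynomial in $X$ of degree at most $3g-3$. Each half-edge is either marked or unmarked (labelled $\varphi$ or $\psi$ in [CGL2]). A graph contributes the product of the following factors.

* An edge with $j$ marked halves gives a polynomial in the generators of weight at most $3-j$.
* A vertex of genus $g'$ with $m$ marked half-edges gives a constant multiple of $P_{g',m}$. This means a constant if $(g',m)=(1,0)$, and zero if $g'=0$ and $m\le2$.

The graph without edges contributes $P_{g,0}$.

**(III) The conifold gap** [CGYZ, Theorem 2]. Let $\omega_0=1+O(\delta^3)$ and $\omega_1=\delta+\frac7{10}\delta^2+O(\delta^3)$ be the holomorphic solutions of (1) at $\delta=0$ with these expansions. The substitution $\varpi\mapsto\omega_0$, $J\mapsto D(\omega_1/\omega_0)$ defines a homomorphism $\iota$ of differential $\mathbb Q(x)$-algebras. For $g\ge2$,
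$$\iota(F_g)=(2g-3)!\,c_g\,5^{1-g}(\omega_1/\omega_0)^{2-2g}+O(1).$$

### 5.2 The conifold leaf

We claim that $P_{g,m}$ is a polynomial in the generators of weight at most $3g-3+m$. The recursion
$$P_{g,m+1}=\big(D+(g-1)(2B_1+X)-mA\big)P_{g,m}$$
reduces the claim to (I) and the case $m=0$, $g\ge2$. In that case use (II) and induction on $g$. A graph with $E\ge1$ edges contributes weight at most $3E+\sum_v(3g_v-3)=3g-3$. This proves the claim.

So, for $g\ge2$,
$$F_g=(\delta\varpi^2/5)^{g-1}\,\mathcal P_g(A,B_1,B_2,B_3,X),\tag{9}$$
where $\mathcal P_g$ has weight at most $3g-3$.

Apply $\iota$ to (9). The functions $\iota(A)$ and $\iota(B_k)$ are holomorphic at $\delta=0$, while $-X\sim1/\delta$. Only the monomial $(-X)^{3g-3}$ can therefore contribute to the coefficient of $\delta^{2-2g}$. By (III),
$$[(-X)^{3g-3}]\,\mathcal P_g=(2g-3)!\,c_g.\tag{10}$$
For $g=2$, the value $1/240$ can also be read from the explicit formula for $F_2$ in [CGL2].

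### 5.3 The Gromov–Witten leaf

Here $\gamma=1$, and (2) gives
$$\kappa:=R(0)=\frac{\sin(\pi/5)\sin(2\pi/5)}{\pi^2}=\frac{\sqrt5}{4\pi^2}.$$
The function $\varpi(e^u)+uR(u)\log(-u)$ is bounded near $u=0$ and has no jump across $u>0$. So it is holomorphic at $0$.

Put $\Lambda=\log(1/\delta)$. Uniformly as $\delta\to0$ with $|\arg\delta|\le\pi$, it follows that
$$\varpi=\varpi(1)-\kappa\delta\Lambda+O(\delta),\quad D\varpi=\kappa\Lambda+O(1),\quad D^2\varpi=O(\delta^{-1}),\quad D^3\varpi=O(\delta^{-2}).$$
Recall that $\log q=-V/\varpi$, with $V$ holomorphic at $u=0$. Writing $\nu=\tau\kappa/\varpi(1)>0$, we obtain
$$\varepsilon:=1-q/q_c=\nu\delta\Lambda+O(\delta),\qquad J=\nu\Lambda+O(1),\qquad DJ=O(\delta^{-1}).\tag{11}$$

Consequently $\delta A$, $\delta B_1$, $\delta^2B_2$ and $\delta^3B_3$ are all $O(1/\Lambda)$, whereas $-\delta X=1+O(\delta)$. The same monomial therefore dominates on this leaf. By (9) and (10),
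$$F_g=(2g-3)!\,c_g\left(\frac{\varpi(1)}{\sqrt5\,\delta}\right)^{2g-2}\big(1+O(1/\Lambda)\big)\qquad(g\ge2).\tag{12}$$
Similarly, (I) gives $P_{1,1}=(12\delta)^{-1}(1+O(1/\Lambda))$.

### 5.4 Analytic continuation

By (11), $\arg(q(x\pm i0)-q_c)\to0$ as $x\downarrow1$. Together with Proposition 3, this shows that for small $\epsilon_0>0$ the domain
$$\Delta=\{q:\ |q|<q_c+\epsilon_0,\ q\ne q_c,\ |\arg(q-q_c)|>\pi/4\}$$
is disjoint from $\Sigma$.

By (8), $x(q)$ maps $\Delta$ biholomorphically onto a subset of $\Omega$. On that subset $J$, $\varpi$ and $\delta$ have no zeros. By (I) and (9), the series $\sum d^3N_{0,d}q^d$, $\sum dN_{1,d}q^d$ and $F_g$ for $g\ge2$ all extend holomorphically to $\Delta$.

We also need $x(q)\to1$ as $q\to q_c$ in $\Delta$. Any cluster point $x_0$ in the compactification of $\Omega$ satisfies $q(x_0)=q_c$. If $x_0$ is on the boundary, Proposition 3 gives $x_0=1$. If $x_0\in\Omega$, a small neighbourhood of $x_0$ maps onto a neighbourhood of $q_c$. The values $q(x)$ for real $x$ slightly below $1$ would then be taken twice, contradicting (8).

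### 5.5 Extracting coefficients

Put $\lambda=\log(1/\varepsilon)$ and $\theta=\tau/(4\pi^2)$, so that $\varpi(1)\nu=\sqrt5\,\theta$. Write $\simeq$ for equality up to a factor $1+O(\log|\lambda|/|\lambda|)$ as $q\to q_c$ in $\Delta$. From (11),
$$\Lambda\simeq\lambda,\qquad\delta J\simeq\varepsilon,\qquad\varpi J\simeq\sqrt5\,\theta\lambda.$$
Hence (I) and (12) give
$$
5+\sum_{d\ge1} d^3N_{0,d}q^d=\frac5{\delta\varpi^2J^3}\simeq\frac1{\theta^2\varepsilon\lambda^2},\qquad
\sum_{d\ge1} dN_{1,d}q^d\simeq\frac1{12\,\varepsilon},
$$
$$F_g\simeq(2g-3)!\,c_g\,(\theta\lambda/\varepsilon)^{2g-2}\qquad(g\ge2).$$

We now use the transfer theorems of Flajolet and Odlyzko [FO]. If $f$ is holomorphic on $\Delta$ and $f\simeq\varepsilon^{-s}\lambda^t$ with $s>0$ and $t\in\mathbb R$, then
$$[q^d]f=q_c^{-d}\,\frac{d^{s-1}(\log d)^t}{\Gamma(s)}\left(1+O\!\left(\frac{\log\log d}{\log d}\right)\right).$$
Taking $(s,t)=(1,-2)$, $(1,0)$ and $(2g-2,2g-2)$ proves the formula for $N_{g,d}$.

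Finally, the Gopakumar–Vafa invariants are defined by
$$\sum_{g\ge0,\,d\ge1}N_{g,d}\,\xi^{2g-2}q^d=\sum_{g\ge0,\;d,k\ge1}\frac{\mathrm{GV}_{g,d}}k\Big(2\sin\frac{k\xi}2\Big)^{2g-2}q^{kd}.$$
Möbius inversion gives constants $c_{g,j}$, independent of $d$, such that
$$\mathrm{GV}_{g,d}+\sum_{j<g}c_{g,j}\mathrm{GV}_{j,d}=\sum_{k\mid d}\mu(k)k^{2g-3}N_{g,d/k}.$$
The terms with $k\ge2$ are exponentially smaller than $N_{g,d}$. By induction on $g$, the terms with $j<g$ are $O(N_{g,d}/d^2)$. So $\mathrm{GV}_{g,d}$ satisfies the same asymptotic formula. ∎
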